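\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\sig}{\sigma_3}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sn}{sn}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{The semi-classical limit of focusing NLS for piecewise smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modulation equations of the focusing nonlinear Schr\"odinger equation are elliptic, and they make no prediction near a point where the initial data fail to be analytic. Jenkins and McLaughlin found the semiclassical limit for one exactly solvable example, the square barrier. We treat general piecewise smooth amplitudes, without explicit scattering data and without modifying the Cauchy data. First, suppose that the amplitude is analytic on each side of a point at which it, or a derivative of any order, jumps. We prove that this point immediately emits a wedge of genus one oscillations, whose modulation does not depend on the order or the size of the jump. Outside the wedge the Cauchy--Kovalevskaya solution remains valid. Second, for real data and with no analyticity assumption, we prove that such a point acts as a wall: under an explicit, generic non-resonance condition, no mass crosses it in the semiclassical limit, at any time.
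\end{abstract}

\maketitle

\section{Introduction and background}

This paper concerns the limit $\eps\downarrow0$ of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\eps\psi_t+\frac{\eps^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=A(x)e^{iS(x)/\eps},
\end{equation}
for amplitudes $A$ which are smooth except at finitely many points. We want to know what such a point does to the solution.

A slowly modulated plane wave with density $\rho$ and velocity $u$ obeys $\rho_t+(\rho u)_x=0$ and $u_t+uu_x-\rho_x=0$, that is,
\begin{equation}\label{mod}
\lambda_t=(\lambda+\re\lambda)\lambda_x,\qquad u=-2\re\lambda,\quad \rho=(\im\lambda)^2 .
\end{equation}
The system is elliptic. For data analytic in a strip it has a Cauchy--Kovalevskaya solution, which describes $\psi$ for a short time \cite{Ger93,Tho08}. For soliton ensembles and for special analytic families, the Riemann--Hilbert method continues the description past the first caustic \cite{KMM03,TVZ04}. The forward scattering problem is understood for wider classes \cite{FK20,HK21}. The numerical experiments of \cite{BK99,CM02} show that the limit is very sensitive to the analyticity of the data.

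The closest rigorous result is that of Jenkins and McLaughlin \cite{JM14} for the barrier $q\chi_{[-L,L]}$. They showed that each edge emits genus one oscillations, which invade the plane wave with speed $2\sqrt2\,q$, and that the solution tends to zero outside $[-L,L]$ at all times. The collision of the two wedges was studied in \cite{EKT16}. The same self-similar wedge had been found by modulation theory \cite{EGKK93,Kam97}. It also appears in the long-time asymptotics of step-like data \cite{BKS11} and of localized perturbations of a constant background \cite{BM17}; in the scaling of \eqref{nls} these perturbations have width $\eps$. In all of these works the background is constant, and the scattering problem is either explicit or independent of the asymptotic parameter.

The barrier was proposed in \cite{JM14} as a model of general non-analytic data. We show that both of its features, the wedge and the confinement, are general properties of a singular point, however weak. For general data the scattering problem has about $1/\eps$ eigenvalues, which are known only approximately, and the inverse problem amplifies errors exponentially. We therefore do not approximate the scattering data. We work with the transfer matrix $T(z)$ of the Lax pair from $(0,0)$ to $(x,t)$, which is entire in $z$ and unitary on $\R$; this is the normalization of the robust scattering transform \cite{BiM19}. We cover the upper half-plane with local holomorphic models for $T^{-1}$. They need to match only up to bounded factors, and the maximum principle takes the place of the small-norm theory.

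\subsection{Statement of the main results}

Throughout, $A\ge0$ and $S$ is real and smooth, with $S'',S'''\in L^1(\R)$. There is a finite set $\Sigma$ such that $A$ is $C^\infty$ up to the endpoints on each component of $\R\setminus\Sigma$, with $A,A',A''$ integrable there. At each \emph{singular point} of $\Sigma$ some derivative $A^{(k)}$ jumps, and the least such $k\ge0$ is its \emph{order}. The solution $\psi$ is the global $L^2$ solution \cite{Tsu87}. We place the point under study at $x=0$. By gauge and Galilean invariance we may assume $S(0)=S'(0)=0$.

The local models are solutions $\Psi(y,s)$ of \eqref{nls} with $\eps=1$. Let $\W(\lambda)$ be the circle of plane waves $\sqrt\rho\,e^{i(uy+(\rho-u^2/2)s+c)}$, $c\in\R$, with $u,\rho$ as in \eqref{mod}. For distinct $\lambda,\alpha\in\C^+$, let $\W(\lambda,\alpha)$ be the torus of periodic traveling waves with spectral branch points $\lambda,\alpha,\lambda^*,\alpha^*$ \cite{Kam97}. Its members differ by a translation and a constant phase, and
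\[
|\Psi|^2=(\im\lambda+\im\alpha)^2-4\im\lambda\im\alpha\,
\sn^2\!\Big(|\lambda-\alpha^*|\big(y-y_0+s\re(\lambda+\alpha)\big);\,\frac{4\im\lambda\im\alpha}{|\lambda-\alpha^*|^2}\Big).
\]
We say that $\psi$ is \emph{asymptotic to} a family $\W_{x,t}$ on a set $\mathcal S$ if, for each $M$ and uniformly on compact subsets of $\mathcal S$,
\[
\inf_{\Psi\in\W_{x,t}}\big\|\psi(x+\eps y,t+\eps s)-\Psi(y,s)\big\|_{L^\infty(|y|,|s|\le M)}\longrightarrow0 .
\]

\begin{thm}\label{thm:wedge}
Suppose that $S$ is analytic at $0$, and that for small $\pm x>0$ the amplitude coincides with a function $A_\pm$ analytic at $0$. Put $q=A_-(0)$, and let $\lambda_{CK}$ be the Cauchy--Kovalevskaya solution of \eqref{mod} with data $-S'/2+iA_-$.
\begin{enumerate}[i.]
\item If $A_+\equiv A_-$, then $\psi$ is asymptotic to $\W(\lambda_{CK})$ on the part $t>0$ of a neighborhood of the origin.
\item If $A_+\not\equiv A_-$ and $V\subset(-\infty,-2\sqrt2\,q)$ is compact, there is $t_V>0$ such that $\psi$ is asymptotic to $\W(\lambda_{CK})$ on $\{x/t\in V,\ 0<t<t_V\}$.
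\item If $A_+\not\equiv A_-$ and $V\subset(-2\sqrt2\,q,0)$ is compact, there is $t_V>0$ such that $\psi$ is asymptotic to $\W(\lambda,\alpha)$ on $\{x/t\in V,\ 0<t<t_V\}$. The branch points are real-analytic functions of $(x/t,t)$ up to $t=0$, they solve the genus one Whitham equations, and
\[
\lambda=iq+O(t),\qquad \alpha=\alpha_0(x/t)+O(t),
\]
with $\alpha_0$ given by Lemma \ref{lem:self}. They are determined by the germs $A_-$ and $S$ alone.
\end{enumerate}
The corresponding statements for $x>0$ follow by reflection.
\end{thm}

For the second result let $S=0$ and $0\in\Sigma$. A level $\eta>0$ is \emph{regular} if it is neither a critical value of $A$ nor a one-sided limit of $A$ at a point of $\Sigma$. By Sard's theorem the regular levels form an open set of full measure. For regular $\eta$, let $b_+=\inf\{x>0:A(x)<\eta\}$ and $b_-=\sup\{x<0:A(x)<\eta\}$, where $x\notin\Sigma$. The set $\Sigma$ cuts $(b_-,b_+)$ into intervals $I_1,\dots,I_d$, with $0\le d\le|\Sigma|+1$. We call $\eta$ \emph{resonant} if there are integers $m_j\ge0$, not all zero, with
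\begin{equation}\label{res}
\sum_{I_j\subset\R_+}m_j\tau_j=\sum_{I_j\subset\R_-}m_j\tau_j,\qquad \tau_j=\int_{I_j}\frac{\dd x}{\sqrt{A^2-\eta^2}} .
\end{equation}

\begin{thm}\label{thm:wall}
Let $S=0$, let $0$ be a singular point of any order, and suppose that the resonant levels have measure zero. Then for every $t\in\R$,
\[
\lim_{\eps\downarrow0}\int_{-\infty}^0|\psi(x,t)|^2\dd x=\int_{-\infty}^0A(x)^2\dd x .
\]
\end{thm}

Some comments on these results follow.
\begin{enumerate}[1.]
\item Theorem \ref{thm:wedge} is a universality statement. On its left, a small jump in the hundredth derivative produces exactly the modulation that results from cutting $A$ off to zero for $x>0$. The theorem is also local, since no analyticity is required away from the origin.

\item Theorem \ref{thm:wall} holds beyond all caustics and for any number of humps. At a point of analyticity, by contrast, the flux in part i is $\rho u=\frac t2(A^4)'+O(t^2)$. A single non-resonant singularity stops this flux for all time. The confinement found in \cite{JM14} is thus not caused by the vacuum outside the barrier.

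\item The non-resonance condition holds in each of the following cases.
\begin{enumerate}[(a)]
\item $A(0+)=0$ or $A(0-)=0$. One side of \eqref{res} is then empty.
\item $A$ is a step function with distinct heights $q_j$, because the functions $(q_j^2-\eta^2)^{-1/2}$ are linearly independent. Every step then keeps its mass forever.
\item $A$ is a positive continuous hump with $\Sigma=\{0\}$, analytic elsewhere, and its one-sided derivatives vanish only at a single local maximum, located away from $0$. For $\eta<A(0)$ the ratio of the downhill to the uphill $\tau_j$ is analytic and tends to $0$ as $\eta\uparrow A(0)$, so it is rational only countably often. For $\eta>A(0)$ we have $d=0$.
\item $A$ is arbitrary, and its right half is stretched by a factor outside a countable set. Indeed, a given relation \eqref{res} holds on disjoint sets of levels for different factors.
\end{enumerate}

\item Unlike \cite{JM14}, we do not compute the phases of the local wave or a rate of convergence. Theorem \ref{thm:wedge} leaves out thin cusps tangent to the edges of the wedge and to the line $x=0$. We do not know whether Theorem \ref{thm:wall} holds for all resonant data.
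\end{enumerate}

\subsection{Outline of the rest of the paper}
Section \ref{sec:forward} collects what we need from the forward problem. Sections \ref{sec:analytic}, \ref{sec:before} and \ref{sec:beyond} prove the three parts of Theorem \ref{thm:wedge}, and the first of them contains the tools common to all three. Section \ref{sec:wall} proves Theorem \ref{thm:wall} and depends only on Section \ref{sec:forward}.

We write $\sigma_1,\sig$ for the Pauli matrices, $e_1,e_2$ for the basis of $\C^2$, $z^*$ for the complex conjugate and $\dagger$ for the adjoint. The open quadrants are $Q_\pm=\{z\in\C^+:\pm\re z>0\}$. The notation $a\asymp b$ means that $|a/b|$ and $|b/a|$ are bounded as $\eps\downarrow0$. The potential theory that we use can be found in \cite{Ran95}.

\section{Forward scattering of piecewise smooth data}\label{sec:forward}

\subsection{Jost solutions and the transfer matrix}
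Equation \eqref{nls} is the compatibility condition \cite{ZS72} of
\[
\eps W_x=\mathcal LW,\quad \mathcal L=\begin{pmatrix}-iz&\psi\\-\psi^*&iz\end{pmatrix},\qquad
i\eps W_t=\left[iz\mathcal L-\frac12\begin{pmatrix}|\psi|^2&\eps\psi_x\\ \eps\psi_x^*&-|\psi|^2\end{pmatrix}\right]W .
\]
Put $\theta=xz+tz^2$. For $z\in\C^+$ the Jost solutions are $m^-e^{-i\theta/\eps}$ and $m^+e^{i\theta/\eps}$, where $m^-\to e_1$ as $x\to-\infty$ and $m^+\to e_2$ as $x\to+\infty$. They are holomorphic in $z$ and depend continuously on $\psi(\cdot,t)\in L^2$. Let $m=(m^-,m^+)$. Then $a(z)=\det m$ is independent of $(x,t)$. Define
\begin{equation}\label{TG}
T(z)=m(x,t,z)\,e^{-i\theta\sig/\eps}\,m(0,0,z)^{-1},\qquad G(z)=m(x,t,z)\,\sig\, m(x,t,z)^{-1}.
\end{equation}

\begin{lem}\label{lem:jost}
We have $|m^\pm|\le1$. The matrix $T$ extends to an entire function with values in $SL_2(\C)$, unitary on $\R$. For fixed $\eps$ and $t$, as $\eta\to\infty$, we have $G(i\eta)\to\sig$, $\eta\,G_{12}(i\eta)\to\psi(\cdot,t)$ in $L^2$, and
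\begin{equation}\label{mass}
-2\eps\eta\log|m^\pm(0,t,i\eta)|\longrightarrow\int_{\R_\pm}|\psi(x,t)|^2\dd x .
\end{equation}
\end{lem}

\begin{proof}
The identity $\eps\partial_x|m^-|^2=-4\im z\,|m_2^-|^2$ gives $|m^-|\le1$. For $z=i\eta$ we have $(2\eta+\eps\partial_x)m_2^-=-\psi^*m_1^-$ and $\eps\partial_xm_1^-=\psi m_2^-$. Hence $m^-\to e_1$ uniformly and $-2\eta m_2^-\to\psi^*$ in $L^2$. In the same way $|m^+|\le 1$, $m^+\to e_2$ and $-2\eta m_1^+\to\psi$. The stated limits follow.

For Schwartz data, $T$ is obtained by integrating the Lax pair along a path from $(0,0)$ to $(x,t)$, so it is entire and unitary on $\R$. In general we approximate the data in $L^2$. On bounded subsets of $\C^+$ the approximations satisfy $0\le\log\|T\|\le C-\log|a|$. The right side is bounded in $L^1$ on bounded sets, because the functions $a$ are bounded by $1$ and have a nonzero limit. Also $\|T(z^*)\|=\|T(z)\|$. By subharmonicity the approximations are locally bounded in $\C$, and Vitali's theorem applies.
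\end{proof}

\subsection{WKB solutions}
At $t=0$ the substitution $W=e^{iS\sig/2\eps}Y$ gives
\begin{equation}\label{ZS}
\eps Y'=L(y,z)Y,\qquad L=\begin{pmatrix}-i(z+S'/2)&A\\-A&i(z+S'/2)\end{pmatrix}.
\end{equation}
Let $Y(y,y_0)$ be the solution equal to $I$ at $y_0$. It is unitary for real $y,y_0,z$. Define
\[
\nu=\sqrt{(z+S'/2)^2+A^2},\qquad \Phi(y,z)=\int_0^y\nu\dd y,\qquad P=e^{\vartheta\sigma_1},
\]
where $\cosh2\vartheta=(z+S'/2)/\nu$ and $\sinh2\vartheta=-iA/\nu$. Then $P\sig P^{-1}=iL/\nu$, which is Hermitian for real $y$ and $z$. The following estimate is classical.

\begin{lem}\label{lem:wkb}
Consider a path from $y_0$ to $y$ in an interval where $L$ is smooth, or in a domain where it is holomorphic. Suppose that $\nu\ne0$ and $\im\Phi$ is nondecreasing along it. With $\phi=\Phi(y)-\Phi(y_0)$,
\[
P(y)^{-1}Y(y,y_0)P(y_0)=e^{-i\phi\sig/\eps}+O\big(\eps\,e^{\im\phi/\eps}\big).
\]
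The implied constant is at most $C(\sup|\vartheta'/\nu|+\operatorname{Var}(\vartheta'/\nu))$, where $C$ depends only on $\int|\vartheta'|$.
\end{lem}

\begin{proof}
The columns of $e^{i\phi/\eps}P^{-1}Y$ satisfy $Z_1'=-\vartheta'Z_2$ and $Z_2'=2i\nu Z_2/\eps-\vartheta'Z_1$. The kernel of the corresponding Volterra system is bounded by $|\vartheta'|$, so $Z$ is bounded. One integration by parts gives the estimate.
\end{proof}

Using the branch $\nu\sim z$, normalize the Jost vectors at the origin by
\begin{equation}\label{n}
n_\pm(z)=m^\pm(0,0,z)\exp\Big(-\frac i\eps\int_{\R_\pm}(z+S'/2-\nu)\dd y\Big).
\end{equation}
For large $z$ with $\im z\ge0$ we have $\im\nu\asymp\im z$ and $P=I+O(1/z)$, and the constant in Lemma \ref{lem:wkb} is $O(z^{-2})$ on each component of $\R\setminus\Sigma$. Hence, for $R$ large and independent of $\eps$,
\begin{equation}\label{large}
Y(y,0)\,(n_-,n_+)=\big(I+O(1/z)\big)e^{-i\Phi(y,z)\sig/\eps},\qquad y\in\R,\quad |z|\ge R/2,\quad \im z\ge0 .
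\end{equation}

\begin{lem}\label{lem:local}
Let $L$ be holomorphic near $y=0$, and fix a branch of $\nu$ with $\nu(0,z_0)\neq0$. There are $\ell,c>0$ and a matrix $W(z)=(w_1,w_2)$, holomorphic in a fixed disk about $z_0$, such that
\begin{equation}\label{local}
Y(y,0)W=\big(P(y)+O(\eps)\big)e^{-i\Phi(y,z)\sig/\eps}\qquad\text{for complex }|y|\le\ell .
\end{equation}
Any two such matrices satisfy $\det(w_j,\tilde w_j)=O(e^{-c/\eps})$ for $j=1,2$.
\end{lem}

\begin{proof}
Put $y_*=-2i\ell\,|\nu|/\nu$, evaluated at $(0,z_0)$. For small $\ell$, $\im\Phi$ increases along every segment from $y_*$ to the disk $|y|\le\ell$. Take $w_1=Y(0,y_*)P(y_*)e_1e^{-i\Phi(y_*)/\eps}$ and apply Lemma \ref{lem:wkb}. Up to a constant factor, $w_2$ is the vector $w_1$ of the opposite branch. For the last claim evaluate the constant Wronskians at $\pm y_*/2$.
\end{proof}

We write $Y_\pm$, $\Phi_\pm$ and $W^\pm=(w_1^\pm,w_2^\pm)$ for the objects built from the germs $A_\pm$. Evaluating Wronskians at $y=\mp\ell$ by \eqref{large} and \eqref{local} gives
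\begin{equation}\label{close}
\det(n_-,w_1^-),\ \det(n_+,w_2^+)=O(e^{-c\im z/\eps}),\qquad R\le|z|\le2R,\quad\im z\ge0 .
\end{equation}

\subsection{Reflection at a singular point}
The ratio $r$ of the first to the second component of $P^{-1}Yw_2$ satisfies
\begin{equation}\label{ric}
r=\frac{i\eps}{2\nu}\big(r'+\vartheta'(1-r^2)\big).
\end{equation}
By Cauchy's estimates, $r$ is asymptotic to the formal power series obtained by iterating \eqref{ric}. If $A$ is only piecewise smooth, $w^\pm_1$ and $w_2^\pm$ denote the formal WKB vectors at $0\pm$.

\begin{lem}\label{lem:refl}
Let $0$ be a singular point of order $k$, let $z\neq0$, and choose any branches of $\nu(0\pm,z)\ne0$. Then $\det(w_2^-,w_2^+)=\eps^{k'}(c(z)+O(\eps))$ with $c(z)\ne0$. Here $k'=k$ if $\nu(0-,z)=\nu(0+,z)$, and $k'=0$ otherwise.
\end{lem}

\begin{proof}
If $k=0$, the matrices $L(0\pm,z)$ have no common eigenvector. Such a vector would be an eigenvector both of their difference and of $z\sig$, which is impossible. If $k\ge1$ and the branches are opposite, the leading terms are eigenvectors of one matrix for different eigenvalues.

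Let $k\ge1$ and let the branches agree. The coefficient of $\eps^j$ in $r$ is $(i/2\nu)^j\vartheta^{(j)}$ plus terms containing fewer than $j$ derivatives of $A$. These coefficients are continuous at $0$ for $j<k$. The one with $j=k$ jumps, because $\partial\vartheta/\partial A=-iz/2\nu^2\ne0$.
\end{proof}

\section{Inverse problem near a point of analyticity}\label{sec:analytic}

In Sections \ref{sec:analytic}--\ref{sec:beyond}, all estimates as $\eps\downarrow0$ are uniform for $(x,t)$ in a compact set on which $t>0$.

\subsection{Frames and the patching lemma}
A \emph{frame} on a relatively open subset of $\overline{\C^+}$ is an $\eps$-dependent matrix $B(z)$, holomorphic and continuous up to $\R$, with $\det B\asymp1$. Two frames are \emph{equivalent} if $B^{-1}\tilde B=O(1)$. They are \emph{matched} if, in addition, the off-diagonal entries of $B^{-1}\tilde B$ tend to zero for $\im z>0$. For frames $(v_1,v_2)e^{if\sig/\eps}$ and $(\tilde v_1,\tilde v_2)e^{if\sig/\eps}$, these entries are comparable to
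\begin{equation}\label{offdiag}
\det(v_1,\tilde v_1)e^{2if/\eps}\qquad\text{and}\qquad\det(v_2,\tilde v_2)e^{-2if/\eps}.
\end{equation}
The diagonal entries are bounded if the four vectors are bounded, or if the frames share a column. We put $G_B=(TB)\sig(TB)^{-1}$. If $TB=O(1)$ and $\tilde B$ is matched to $B$, then $G_B-G_{\tilde B}\to0$ for $\im z>0$.

\begin{lem}\label{lem:patch}
Let $p\in\R$, and let finitely many relatively open sets $O_j$ cover $\overline{\C^+}\setminus\{p\}$. Suppose that on $\overline{\C^+}\setminus\{p\}$ there are smooth functions $0\le\chi_j\le1$, supported in $O_j$, with $\max_j\chi_j=1$ and $|\Delta\chi_j|\le C|z-p|^{-2}$. Let $B_j$ be frames on $O_j$ which are equivalent on overlaps, are $O(1)$ on $\R$, and satisfy $\limsup_{z\to\infty}\|TB_j\|\le2$.
\begin{enumerate}[i.]
\item If the frames are bounded near $p$ for each $\eps$, then $TB_j=O(1)$ on $O_j$.
\item Put $\delta=\eps^{2/5}$. Suppose that the hypotheses hold only for $|z-p|\ge\delta$, and that $\log\|B_j\|=O(\delta^2/\eps)$ when $|z-p|\asymp\delta$. Then $TB_j=O(1)$ for $|z-p|\ge\eps^{1/5}$.
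\end{enumerate}
\end{lem}

\begin{proof}
Consider
\[
D(z)=\max_{j:\,z\in O_j}\big(\log\|TB_j\|+K\chi_j\big)+K'\big(\arg(z-p)\big)^2 .
\]
The functions $\log\|TB_j\|$ differ by $O(1)$ on overlaps. So for large $K$ the $j$th term is not the largest near $\partial O_j$. Since $\Delta(\arg(z-p))^2=2|z-p|^{-2}$, for large $K'$ the function $D$ is locally a maximum of subharmonic functions. It is at most $C$ on $\R$ and at infinity. The maximum principle gives part i.

In part ii, let $M$ be the maximum of $\max(D,0)$ on $|z-p|=\delta$. Comparison with the harmonic measure of this semicircle gives
\[
D\le C+C_1M\delta/|z-p|,\qquad C_1\ge1 .
\]
Hence $\log\|T\|\le M/2+O(\delta^2/\eps)$ on $|z-p|=2C_1\delta$. Since $\log\|T\|=0$ on $\R$, the same bound holds in the whole half-disk. Thus $M\le M/2+O(\delta^2/\eps)$, and $M\delta=O(\eps^{1/5})$.
\end{proof}

\subsection{The exterior frame and the recovery of $\psi$}
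In each case we construct a phase function $f$, which plays the part of the $g$-function. It is holomorphic for $|z|>R/2$ and real on $\R$, and $f-\theta$ is bounded there uniformly in $\eps$. On $|z|>R$ we use the frame
\[
B_\infty=(n_-,n_+)e^{if\sig/\eps}.
\]
Then $G_{B_\infty}=G$. As $z\to\infty$, both $\im(f-\theta)$ and the integrals in \eqref{n} tend to zero. So \eqref{TG} and $|m^\pm|\le1$ give $\limsup\|TB_\infty\|\le2$.

By a \emph{limit} we mean a limit along a sequence $\eps\to0$ on which $(x,t)$ and $f$ also converge. We use the reflection principle in the following form. If holomorphic matrices are uniformly bounded in a half-disk and Hermitian up to $o(1)$ on its diameter, then their limits extend across the diameter and are Hermitian on it.

\begin{prop}\label{prop:recover}
Suppose that $TB_\infty=O(1)$ for $|z|>R$. Then every limit $G_\infty$ of $G$ extends holomorphically to $R<|z|\le\infty$, is Hermitian on $\R$, and equals $\sig$ at infinity.

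Let $\RR^2$ be $(z-\lambda)(z-\lambda^*)$ or $(z-\lambda)(z-\lambda^*)(z-\alpha)(z-\alpha^*)$, with branch points continuous in $(x,t)$. If $\RR G_\infty$ extends to an entire function for every limit, then $\psi$ is asymptotic to $\W(\lambda)$ or $\W(\lambda,\alpha)$ respectively.
\end{prop}

\begin{proof}
Let $J=(y_1,y_2)$ be a component of $\R\setminus\Sigma$. Starting the first column at $y_1$ and the second at $y_2$, Lemma \ref{lem:wkb} gives a solution $Y_J$ of \eqref{ZS} equal to $(P+O(\eps/z^2))e^{-i\Phi\sig/\eps}$ on $J$. Put $B_J=Y_J(0)e^{if\sig/\eps}$ and $G_J=G_{B_J}$. For real $z$ the matrices $T$ and $Y$ are unitary, so
\begin{equation}\label{herm}
G_J-G_J^\dagger=O(\eps/z^2),\qquad z\in\R .
\end{equation}
Evaluate Wronskians at $y_1$ and $y_2$, using \eqref{large}. This shows that $B_\infty^{-1}B_J$ has a bounded diagonal and off-diagonal entries
\begin{equation}\label{BJ}
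O\big(e^{-2\im(f-\Phi(y_1,z))/\eps}\big)\qquad\text{and}\qquad O\big(e^{-2\im(\Phi(y_2,z)-f)/\eps}\big).
\end{equation}
An entry vanishes if its endpoint is infinite. Since $f'\sim2tz$, for all but finitely many real $z$ with $|z|>R$ some $J$ satisfies $\partial_z\Phi(y_1,z)<f'(z)<\partial_z\Phi(y_2,z)$ in the limit. In a half-disk about such a point $B_J$ is matched to $B_\infty$, and \eqref{herm} extends $G_\infty$ by reflection. The exceptional points and infinity are removable, since $G_\infty$ is bounded.

Next fix a large $R_1$. For $|z|\ge R_1$ let $\hat G=G$ when $\pi/4<\arg z<3\pi/4$. For $0\le\arg z<\pi/4$ let $\hat G=G_J$ with $J$ the last component, and for $3\pi/4<\arg z\le\pi$ use the first component. Extend by $\hat G(z^*)=\hat G(z)^\dagger$, and extend $G$ in the same way. By \eqref{herm} and \eqref{BJ}, $\hat G$ is bounded and its jumps on the six rays have $L^1$ norm $O(\eps)$. Cauchy's formula and $G(i\eta)\to\sig$ give, for $z=i\eta$ with $\eta>2R_1$,
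\[
G(z)=\sig-\frac1{2\pi i}\oint_{|w|=R_1}\frac{\hat G(w)}{w-z}\dd w+O(\eps/z).
\]
Hence $G_\infty(\infty)=\sig$. By \eqref{BJ}, $\hat G-G\to0$ in $L^1$ of the circle. So Lemma \ref{lem:jost} yields, for each $t$ and almost every $x$,
\begin{equation}\label{recover}
\psi(x,t)=-\frac1{2\pi}\oint_{|z|=R_1}G_{12}(z)\dd z+o(1).
\end{equation}

Thus $\psi$ is bounded. Since $\eps G_x=[\mathcal L,G]$, the functions $\psi(x+\eps y,t+\eps s)$ are uniformly Lipschitz in $y$ up to an error $o(1)$. By \eqref{nls} their mollifications in $y$ are uniformly Lipschitz in $s$. So every sequence has a subsequence converging locally uniformly to a solution $\Psi$ of NLS. For each $s$, a further subsequence gives a matrix polynomial $\Pi=\RR G_\infty$. It is Hermitian on $\R$, has leading coefficient $\sig$, and satisfies
\[
\Pi^2=\RR^2I,\qquad \Pi_y=[\mathcal L_\Psi,\Pi].
\]
This is the standard characterization of the families $\W$ \cite{Kam97}. In degree one, comparing coefficients gives $|\Psi|=|\im\lambda|$ and $\Psi_y=-2i\re\lambda\,\Psi$. In degree two it gives $\frac12\Psi_{yy}+|\Psi|^2\Psi=-i\re(\lambda+\alpha)\Psi_y+c\Psi$, with a real constant $c$ determined by $\RR$. So $\Psi$ is a traveling wave with spectral curve $\RR^2$.
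\end{proof}

\subsection{The genus zero phase function}
We model $T$ by the transfer matrix of the initial data from $0$ to a complex point $\xi(z)$. This point is found from a nonlinear factorization problem, of the kind used for dispersionless hierarchies \cite{TT95}. Only the germs $A_-$ and $S$ enter. Put $\nu_0=\sqrt{z^2+q^2}$.

Let $\xi$ range over the Banach algebra of power series which converge absolutely on $|z|=2R$. We require that the Laurent series of
\[
\big(\Phi_-(\xi(z),z)-\theta\big)/\nu_0
\]
on that circle contain only negative powers. Since $\Phi_-(\xi,z)/\nu_0=\xi+O(\xi^2)$, the implicit function theorem gives a unique small solution for small $(x,t)$. It is analytic in $(x,t)$ and real on $\R$, and
\begin{equation}\label{xi}
\xi=x+tz+O(x^2+t^2),\qquad \xi|_{t=0}=x .
\end{equation}
Define $f(z)=\Phi_-(\xi(z),z)$ for $|z|<2R$ away from $\pm iq$. By construction $f$ extends to $|z|>R/2$, and $f-\theta=O(|x|+t)$ there. In particular $|\im f|\le C(|x|+t)\im z$ for $R\le|z|\le2R$.

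Let $\lambda$ be the root near $iq$ of
\begin{equation}\label{lambda}
\lambda=\big(-\tfrac12S'+iA_-\big)\big(\xi(\lambda)\big).
\end{equation}
By Rouch\'e's theorem, $\nu(\xi(z),z)$ equals $\RR=\sqrt{(z-\lambda)(z-\lambda^*)}$ times a zero-free holomorphic function in $|z|<2R$. Now $f_x=\nu\xi_x$ and $f_t=\nu\xi_t$, while $f_x=z+O(1)$ and $f_t=z^2+O(1)$ at infinity. Liouville's theorem gives $f_x=\RR$ and $f_t=(z+\re\lambda)\RR$. Hence $\xi_t=(z+\re\lambda)\xi_x$, and differentiating \eqref{lambda} gives \eqref{mod}. By \eqref{xi}, $\lambda=\lambda_{CK}$.

\subsection{Proof of Theorem \ref{thm:wedge}, part one}
On $|z|<2R$ take the frame
\begin{equation}\label{Bxi}
B_\xi=Y_-(\xi(z),0)^{-1},
\end{equation}
which is unitary on $\R$. We compare it with $B_\infty$ through the frames
\[
B_\pm=W^\pm e^{if\sig/\eps}.
\]
Here and below $W^\pm$ is defined only on each of finitely many disks, and we subdivide our covers accordingly. By Lemma \ref{lem:local} and \eqref{offdiag}, different choices give matched frames once $|x|+t$ is small. By \eqref{local},
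\begin{equation}\label{xiW}
B_\xi^{-1}B_-=P(\xi(z),z)+O(\eps).
\end{equation}
In the present case $W^+=W^-$. So \eqref{close} and \eqref{offdiag} show that $B_-$ is matched to $B_\infty$ on $R<|z|<2R$, for small $|x|+t$. By Lemma \ref{lem:patch}, $TB_\xi$ and $TB_\infty$ are $O(1)$.

By unitarity on $\R$, $TB_\xi$ is bounded in the full disk. Let $E$ be a limit of it. Then \eqref{xiW} gives
\begin{equation}\label{Gxi}
G_\infty=E\,\frac{iL(\xi(z),z)}{\nu(\xi(z),z)}\,E^{-1}.
\end{equation}
Hence $\RR G_\infty$ is entire, and Proposition \ref{prop:recover} applies. \qed

\section{Inverse problem near a singular point, before breaking}\label{sec:before}

\subsection{Contour selection}
Let $v=x/t<-2\sqrt2\,q$, and keep $\xi$ and $f$ from the last section. By \eqref{xi}, $f=tf_0+O(t^2)$ with $f_0=(z+v)\nu_0$.

Suppose $q>0$. Then $f_0'=(2z^2+vz+q^2)/\nu_0$ has two zeros $0<p_0'<p_0$, and $\im f_0\neq0$ on $i\R_+\setminus\{iq\}$. The zero set of $\im f_0$ in $\C^+$ has one arc ending at each of $iq$, $p_0'$, $p_0$ and $\infty$. By the maximum principle it has no closed curve and no arc from $p'_0$ to $p_0$. So it consists of two disjoint arcs in $Q_+$. One joins $p_0'$ to $iq$, and the other, $\Gamma_\infty$, joins $p_0$ to $\infty$. If $q=0$, let $\Gamma_\infty$ be the ray $\re z=-v/2$.

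Let $\Omega_-$ and $\Omega_+$ be the parts of $\C^+$ to the left and right of $\Gamma_\infty$. Near $\overline{\Omega_+}\subset\{\re z>0\}$ we use the principal branches of $\nu(0\pm,z)$, which do not vanish. Then $\im f_0>0$ in $\Omega_+$. Also $\im f_0<0$ just to the left of $\Gamma_\infty$, and in $\Omega_-\cap\{|z|\ge R\}$ if $R$ is large.

\subsection{Proof of Theorem \ref{thm:wedge}, part two}
Inside $|z|<2R$ we use three frames. On a thin neighborhood of $\overline{\Gamma_\infty}$ take
\begin{equation}\label{BGinf}
B_{\Gamma_\infty}=(w_1^-,w_2^+)e^{if\sig/\eps},
\end{equation}
which is a frame by Lemma \ref{lem:refl}. Outside a thinner neighborhood take $B_\xi$ on $\Omega_-$ and $B_+$ on $\Omega_+$. All three are $O(1)$ on $\R$.

For small $t$, $\im f$ has the sign of $\im f_0$ on the overlaps which involve $B_\xi$ or $B_+$. This remains true up to $\R$, where $f$ is real and $f_0'\ne0$. The frame $B_{\Gamma_\infty}$ shares its first column with $B_-$ and its second with $B_+$. By \eqref{offdiag} it is matched to $B_-$ where $\im f\le0$, and to $B_+$ where $\im f\ge0$. On $R<|z|<2R$, each of $B_-$, $B_{\Gamma_\infty}$ and $B_+$ is matched to $B_\infty$ on its own set. Indeed the entries \eqref{offdiag} containing $w_1^-$ or $w_2^+$ are controlled by \eqref{close}, and the others by the sign of $\im f$. With \eqref{xiW}, Lemma \ref{lem:patch} shows that all the products $TB$ are $O(1)$.

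The limits of $G_B$ for the matched frames define one holomorphic function $G_\infty$, given in $\Omega_-$ by \eqref{Gxi}. On $\R$ the matrices $G_{B_\pm}=TW^\pm\sig(TW^\pm)^{-1}$ are Hermitian up to $O(\eps)$. Let $p$ be the stationary point of $f$ near $p_0$. In a half-disk about any other real point near $p$, one of $B_\pm$ is matched to $B_{\Gamma_\infty}$. So $\RR G_\infty$ extends across $\R\setminus\{p\}$. It is bounded near $p$, hence entire, and Proposition \ref{prop:recover} applies. \qed

\section{Inverse problem near a singular point, beyond breaking}\label{sec:beyond}

Now let $-2\sqrt2\,q<v<0$. For $\alpha=\alpha_1+i\alpha_2\in Q_+$ put
\[
h_\alpha(z)=\left(\frac{(z-\alpha)(z-\alpha^*)}{z^2+q^2}\right)^{1/2},\qquad h_\alpha(\infty)=1,
\]
with cuts in $\re z>0$.

\subsection{The self-similar genus one ansatz}
The leading term of the phase function is the one used for the barrier in \cite[Section 5]{JM14}. We include a proof, because we need its nondegeneracy and the position of its level curves.

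\begin{lem}\label{lem:self}
There are unique $\alpha=\alpha_0(v)\in Q_+$ and $p=p_0(v)>0$ such that $f_0(z)=2\int_{iq}^z(w-p)h_\alpha(w)\dd w$ satisfies
\begin{equation}\label{three}
f_0'=2z+v+O(z^{-2}),\qquad \im f_0(0)=0 .
\end{equation}
These three real equations for $(p,\alpha_1,\alpha_2)$ have nonzero Jacobian. The zero set of $\im f_0$ in $\C^+$ consists of three arcs $\gamma$, $\Gamma_0$, $\Gamma_\infty$ in $Q_+$, which join $\alpha_0$ to $iq$, $p_0$, $\infty$. The curve $\Gamma_0\cup\Gamma_\infty$ divides $\C^+$ into $\Omega_-\supset\gamma$ and $\Omega_+\subset Q_+$. For the branch cut along $\gamma\cup\Gamma_0$, we have $\im f_0<0$ in $\Omega_-\setminus\overline\gamma$ and $\im f_0>0$ in $\Omega_+$.
\end{lem}

\begin{proof}
The condition at infinity reads $p=-v/2-\alpha_1$ and $\alpha_2^2=q^2-2p\alpha_1$. Since $v^2<8q^2$, it determines $p>0$ and $\alpha_2>0$ for each $\alpha_1\in(0,-v/2)$. The remaining condition is
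\[
J(\alpha_1):=\int_0^q\re f_0'(i\eta)\dd\eta=0 .
\]
On the imaginary axis $h_\alpha^2=(\eta^2-|\alpha|^2+2i\alpha_1\eta)/(\eta^2-q^2)$. Hence $\arg h_\alpha\in(0,\pi/2)$ for $\eta>q$. For $0<\eta<q$, $\arg h_\alpha$ decreases from $0$ and stays above $-\pi/2$. As $\alpha_1\to0$ we have $J\to vq<0$. At $\alpha_1=-v/2$ we have $p=0$ and $J>0$.

The three leading coefficients of $(z-p)^2(z-\alpha)(z-\alpha^*)$ do not depend on $\alpha_1$. Its $\alpha_1$-derivative is therefore a constant multiple of $z-p$, namely $2|\alpha-p|^2(z-p)$. So
\[
\partial_{\alpha_1}f_0'=\frac{2|\alpha-p|^2}{(z^2+q^2)h_\alpha},
\]
and $J'>0$. This gives existence, uniqueness and nondegeneracy.

We have $\partial_\eta\im f_0(i\eta)=\re f_0'(i\eta)$, which is negative for $\eta>q$. For $0<\eta<q$ the argument of $-f_0'=2(p-i\eta)h_\alpha$ decreases from $0$ and stays above $-\pi$. So $\re f_0'$ changes sign once, from negative to positive. As $\im f_0$ vanishes at $0$ and $iq$, it is negative on $i\R_+\setminus\{iq\}$.

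Cut $\C^+$ along any path in $Q_+$ from $iq$ through $\alpha$ to $p$. By \eqref{three}, $f_0$ is real on $\R$. It changes sign across the first part of the cut, so it jumps by $2f_0(\alpha)$ across the second. Hence $f_0(\alpha)$ is real, and $|\im f_0|$ is single-valued and subharmonic. Its zero set has three arcs at $\alpha$ and one at each of $iq$, $p$, $\infty$. It has no other endpoints and, by the maximum principle, no loops. This gives the three arcs. They cannot cross the imaginary axis, and the signs follow from the sign on that axis.
\end{proof}

\subsection{Constructing the genus one phase function}
Two corrections are needed. Near $iq$ the phase must follow the nonconstant background. At $\alpha$ it must compensate for the small reflection coefficient $\eps^k$ of Lemma \ref{lem:refl}. Fix a small $r$ with $\{|z-iq|\le3r\}\subset\Omega_-$, and put $\D=\{|z-iq|<r\}$. The cuts $\gamma$ and $\Gamma_0$ are moved slightly along with their endpoints.

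\begin{lem}\label{lem:phase}
For small $t>0$ and small $\kappa/t\in\R$ there are points $\alpha$ and $p\in\R$, a function $\xi=O(t)$ holomorphic in $\D$, and a function $f$ holomorphic in $\C^+\setminus(\gamma\cup\Gamma_0\cup\{|z-iq|\le r/2\})$, with the following properties.
\begin{enumerate}[1.]
\item $f(z)=\Phi_-(\xi(z),z)$ for $r/2<|z-iq|<r$.
\item $f$ is real on $\R\setminus\{p\}$, and $f-\theta$ is holomorphic at infinity.
\item $f'/h_\alpha$ is holomorphic across the cuts and at $\alpha$, where it is nonzero.
\item $f$ changes sign across $\gamma$. On $\Gamma_0$ its value from $\Omega_+$ exceeds its value from $\Omega_-$ by $2f(\alpha)$, where $f(\alpha)$ is the limit from $\Omega_+$. Moreover $\im f(\alpha)=\kappa$.
\end{enumerate}
For $\kappa=0$, the quantities $\alpha$, $p$, $\xi/t$ and $f/t$ are analytic in $(v,t)$ up to $t=0$, where $(\alpha,p,f/t)=(\alpha_0,p_0,f_0)$, and $f'(p)=0$. For fixed $t$, the parameter $\kappa$ does not change $p$. It changes $\alpha$ and $\xi$ by $O(\kappa)$, and $f$ by $O(\kappa(1+|\log|z-p||))$ on bounded sets away from $\alpha$.
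\end{lem}

\begin{proof}
The unknowns are $\alpha$, a real number $p_1$, and $X=\xi/t$. We take $X$ in the Banach algebra $\mathfrak B$ of power series in $z-iq$ which converge absolutely on $\partial\D$. The parameters are $v,t,p$ and a real number $\beta$. Write
\[
\Phi_-(tX,z)=t\nu_0\big(X+tN(X,z,t)\big).
\]
Here $N$ is single-valued and holomorphic for $r/4<|z-iq|<2r$, bounded $X$ and small $t$. Let $F$ be the sum of the negative powers in the Laurent series of
\[
t\,h_\alpha^{-1}\frac{d}{dz}\big(\nu_0N(X(z),z,t)\big)
\]
on $r/4<|z-iq|<r$. It is holomorphic for $|z-iq|>r/4$. Define
\[
f'=t\,h_\alpha(z)\Big(2(z-p_1)+F(z)+F(z^*)^*+\frac{\beta}{z-p}\Big).
\]
On the annulus $f'$ is a series in half-odd powers of $z-iq$. Let $f$ be its unique primitive of the same form.

By the choice of $F$, the derivative of $f-\Phi_-(tX(z),z)$ is $h_\alpha$ times a function holomorphic in $\D$. Therefore
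\[
H:=f/(t\nu_0)-X-tN(X,\cdot,t)
\]
belongs to $\mathfrak B$. We impose $H=0$, together with the three conditions \eqref{three} for $f/t$. These equations are real-analytic in all variables. At $t=\beta=0$ they have the solution $X=f_0/\nu_0$, $\alpha=\alpha_0$, $p_1=p_0$. There $f/t$ does not depend on $X$, so the derivative is block triangular. Its diagonal blocks are $-I$ and the Jacobian of Lemma \ref{lem:self}. The implicit function theorem applies.

For $\beta=0$ the solution does not involve $p$. We let $p$ be the zero near $p_0$ of the resulting $f'$, which is real by symmetry. We then choose $\beta$ so that the residue of $f'$ at $p$ is $2\kappa/\pi$.

Properties 1--3 and the dependence on parameters are now clear. The sign change across $\gamma$ is inherited from the annulus, and following $f$ around $\alpha$ gives the jump $2f(\alpha)$. Finally, continue $f$ from $(p,\infty)$ over $p$ to the left. It acquires the imaginary part $\pi\cdot2\kappa/\pi$, while the value from $\Omega_-$ is real. So $\im f(\alpha)=\kappa$.
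\end{proof}

The branch points in Theorem \ref{thm:wedge} are $\alpha$ and the root $\lambda$ of \eqref{lambda}, both taken at $\kappa=0$. They involve only $A_-$ and $S$. Let $\RR^2$ be the corresponding quartic. Near $iq$, the functions $f_x=\nu\xi_x$ and $f_t=\nu\xi_t$ are holomorphic multiples of $(z-\lambda)^{1/2}$. Near $\alpha$ they are real constants plus holomorphic multiples of $(z-\alpha)^{1/2}$. So $df_x$ and $df_t$ are the Abelian differentials on the curve of $\RR$ with real periods and with principal parts $\pm dz$ and $\pm2z\,dz$ at infinity. The identity $\partial_t\,df_x=\partial_x\,df_t$ is the Whitham system in the form of \cite{FFM80}.

\subsection{Constructing the frames}
Let $k$ be the order of the singular point, and apply Lemma \ref{lem:phase} with
\[
\kappa=\tfrac k2\,\eps\log(1/\eps),\qquad\text{so that}\qquad|e^{2if(\alpha)/\eps}|=\eps^k .
\]
The branch of $\nu(0-,z)=\nu_0$ is cut along $\gamma\cup\Gamma_0$. On $\Omega_+$ both $\nu(0\pm,z)$ are principal. Inside $|z|<2R$ we use:
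\begin{itemize}
\item $B_\xi$ on $\D$, defined by \eqref{Bxi} with the new $\xi$;
\item a frame $B_\alpha$, constructed below, on a small disk about $\alpha_0$;
\item $B_{\Gamma_\infty}$ from \eqref{BGinf} and
\[
B_{\Gamma_0}=\big(e^{-2if(\alpha)/\eps}w_2^-,\;w_2^+\big)e^{if\sig/\eps}
\]
on thin neighborhoods of $\Gamma_\infty$ and $\Gamma_0$ outside a smaller disk about $\alpha_0$, with all branches continued from $\Omega_+$;
\item $B_\pm$ on what remains of $\Omega_\pm$ after removing thinner neighborhoods of these curves, the smaller disk, and $\{|z-iq|\le r/2\}$.
\end{itemize}
Near $p$, the sets of $B_+$, $B_{\Gamma_0}$ and $B_-$ are the sectors in which $\arg(z-p)$ lies in $[0,3\pi/8)$, $(\pi/8,7\pi/8)$ and $(5\pi/8,\pi]$. The cutoffs of Lemma \ref{lem:patch} can then be taken to depend only on the angle near $p$.

Lemma \ref{lem:refl} and the choice of $\kappa$ give $\det B_{\Gamma_0}\asymp1$. This is the step that uses the singularity. For analytic data $w_2^-$ and $w_2^+$ would be parallel.

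Across $\gamma$ both $f$ and $\nu_0$ change sign. Up to constant factors this only interchanges the columns of $B_-$. So the two continuations of $B_-$ across $\gamma$ are equivalent, and $G_{B_-}$ changes sign. Next, take $t$ small and then $\eps$ small. By Lemmas \ref{lem:self} and \ref{lem:phase}, on the overlaps of $B_\pm$ with $B_{\Gamma_0}$ and $B_{\Gamma_\infty}$,
\begin{equation}\label{sign}
\pm\im f\ge c|z-p|^2\qquad\text{for }|z-p|\ge\eps^{2/5}.
\end{equation}
The contribution of $\kappa$ is negligible here, being $O(\eps\log^2\eps)$.

In $\Omega_+$ the frame $B_{\Gamma_0}$ shares its second column with $B_+$. By property 4, in $\Omega_-$ it shares its first column with $B_-$, up to a constant factor. In both cases the remaining off-diagonal entry is $O(\eps^{-k}e^{-2|\im f|/\eps})$, which tends to zero by \eqref{sign}. The frames $B_{\Gamma_\infty}$ and $B_\infty$ are matched to their neighbors as in Section \ref{sec:before}. The frame $B_\xi$ is equivalent to $B_-$ by property 1 and \eqref{xiW}.

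It remains to define $B_\alpha$, a form of the Airy parametrix \cite{DKMVZ99}. With branches continued from $\Omega_+$, put
\[
v_0=e^{-if(\alpha)/\eps}w_2^+,\qquad v_1=e^{if(\alpha)/\eps}w_1^-,\qquad v_2=e^{-if(\alpha)/\eps}w_2^- .
\]
By Lemma \ref{lem:refl}, $c_j:=\det(v_{j+1},v_{j+2})\asymp1$, with indices modulo $3$. Also $\sum c_jv_j=0$. Define a conformal coordinate by $\frac23\zeta^{3/2}=-i(f-f(\alpha))$, with the positive $\zeta$-axis in $\Omega_+$. Number the three sectors at $\alpha$ as follows: $0$ is $\Omega_+$, $1$ lies between $\Gamma_\infty$ and $\gamma$, and $2$ lies between $\gamma$ and $\Gamma_0$. Let $\omega_j$ be the cube root of unity for which $\omega_j\zeta$ is positive in the middle of sector $j$. The functions $y_j(\zeta)=\omega_j\Ai(\omega_j\zeta)$ have sum zero and constant nonzero Wronskians. So there is a frame $B_\alpha$ with
\[
B_\alpha\begin{pmatrix}\eps^{-1/6}y_j(\eps^{-2/3}\zeta)\\ \eps^{1/6}y_j'(\eps^{-2/3}\zeta)\end{pmatrix}=c_jv_j,\qquad j=0,1,2 .
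\]
On the overlap annulus we may replace $B_+$ by $B_{\Gamma_\infty}$, to which it is matched. Every column of $B_-$, $B_{\Gamma_0}$ and $B_{\Gamma_\infty}$ there has the form $v_j\exp(\frac{2}{3\eps}(\omega_j\zeta)^{3/2})$ with $|\arg\omega_j\zeta|<\pi$, up to a constant factor. Let $B$ be one of these frames. The asymptotics of $\Ai$ show that $B_\alpha^{-1}B$ is bounded, and that its columns become parallel to $(1,\pm\zeta^{1/2})^{\mathsf T}$.

\subsection{Proof of Theorem \ref{thm:wedge}, part three}
The frames which meet $\R$ are $B_\pm$ and $B_\infty$, and they are $O(1)$ there. For $|z-p|\asymp\delta=\eps^{2/5}$ we have $\im f=O(\delta^2)$, so $\log\|B\|=O(\delta^2/\eps)$. By Lemma \ref{lem:patch}.ii, all the products $TB$ are $O(1)$ for $|z-p|\ge\eps^{1/5}$.

The limits of $G_B$ for the matched frames define a holomorphic function $G_\infty$ whose only discontinuity is a change of sign across $\gamma$. It extends into $\D$ by \eqref{Gxi}. It extends into the disk about $\alpha$ as
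\[
\pm E_\alpha\begin{pmatrix}0&\zeta^{-1/2}\\ \zeta^{1/2}&0\end{pmatrix}E_\alpha^{-1},\qquad E_\alpha=\lim TB_\alpha .
\]
So $\RR G_\infty$ is holomorphic in $\C^+$. As in Section \ref{sec:before}, it extends by reflection across $\R\setminus\{p\}$ and is bounded near $p$. Hence it is entire, and Proposition \ref{prop:recover} applies. The smallness conditions on $t$ are locally uniform in $v$, which gives $t_V$. \qed

\section{Inverse analysis at the singular point for all times}\label{sec:wall}

We now assume the hypotheses of Theorem \ref{thm:wall} and take $x=0$. By complex conjugation we may assume $t>0$.

\subsection{Reduction to an upper bound}
For $z\in\C^+$, with $\im\nu\ge0$, define
\[
\Lambda_\pm(z)=\int_{\R_\pm}\im(z-\nu)\dd y=\int_0^\infty\log\left|\frac{z+i\eta}{z-i\eta}\right|\omega_\pm(\eta)\dd\eta,\qquad
\omega_\pm(\eta)=\frac\eta\pi\int_{\R_\pm\cap\{A>\eta\}}\frac{\dd y}{\sqrt{A^2-\eta^2}} .
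\]
The second expression is the Riesz representation of the first. Since $|z-\nu|\le\min(A,A^2/|z|)$, the functions $\Lambda_\pm$ are continuous on $\overline{\C^+}$ and vanish on $\R$ and at infinity. The densities $\omega_\pm$ are integrable, and smooth at regular levels. Put
\[
D_\eps(z)=\max_\pm\big(\eps\log|m^\pm(0,t,z)|+\Lambda_\pm(z)\big).
\]

\begin{prop}\label{prop:upper}
$\limsup_{\eps\downarrow0}\sup_{\C^+}D_\eps\le0$.
\end{prop}

This implies Theorem \ref{thm:wall}. The function $-\eps\log|m^\pm|$ is nonnegative and superharmonic, and is at least $\Lambda_\pm-o(1)$ on a semicircle $|z|=R>\sup A$. Outside the semicircle it is therefore at least $\Lambda_\pm-o(1)R/|z|$. As $2\eta\Lambda_\pm(i\eta)\to\int_{\R_\pm}A^2$, \eqref{mass} gives $\int_{\R_\pm}|\psi|^2\ge\int_{\R_\pm}A^2-o(1)$. The total mass is conserved, so both inequalities become equalities in the limit.

We prove the proposition by magnifying a point of the imaginary axis at which it would fail. Let $\eta_\eps$ converge to a regular level $\eta_0$, and write
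\[
z=i\eta_\eps+\eps l\,w,\qquad l=\log(1/\eps),\qquad \eta=-iz,\qquad \mathcal E=e^{itz^2/\eps}.
\]
From now on $w$ ranges over compact sets. A \emph{symbol} is an asymptotic power series in $\eps$ whose coefficients are smooth functions of $\eta$ near $\eta_0$. It is \emph{elliptic} if its coefficient of $\eps^0$ does not vanish. We regard symbols and smooth phases as entire functions of $w$, by replacing them with Taylor polynomials at $(\eta_\eps,0)$ whose degrees tend to infinity slowly enough. This is unambiguous modulo $O(\eps^\infty)$.

\subsection{Multi-harmonic expansion of the Jost vectors}
Each interval $I_j$ contributes a harmonic. Taking the upper sign for $I_j\subset\R_+$ and the lower sign for $I_j\subset\R_-$, put
\[
\Theta_j=\pm\int_{I_j}\sqrt{A^2-\eta^2}\dd y,\qquad \zeta_j=e^{2i\Theta_j/\eps}.
\]
Since $\Theta_j'=\mp\eta\tau_j$, with $\tau_j$ evaluated at $\eta_\eps$ we have
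\begin{equation}\label{sizes}
\zeta_j\asymp\eps^{\pm2\eta_\eps\tau_j\re w},\qquad \mathcal E^2\asymp\eps^{4t\eta_\eps\re w}.
\end{equation}
The vectors $n_\pm$ are defined in each of $Q_+$ and $Q_-$ by \eqref{n}.

\begin{lem}\label{lem:harm}
There are vectors $N_\pm$, polynomial in the $\zeta_j$ with $I_j\subset\R_\pm$, of degree at most one in each and with symbols as coefficients, such that the following hold.
\begin{enumerate}[i.]
\item $\Delta:=\det(N_-,N_+)|_{\zeta=0}$ is $\eps^{k'}$ times an elliptic symbol, where $k'\in\{0,k\}$.
\item For $\pm\re w>0$ we have $n_\pm=c_\pm N_\pm+O(\eps^\infty)$, with scalars $c_\pm\asymp1$.
\item For $\re w\ne0$ we have $|n_\pm|\asymp1$ and $\det(n_-,n_+)\asymp1$.
\item $n_\pm=O(\eps^{-C|\re w|})$, uniformly up to $\re w=0$.
\end{enumerate}
Statements ii and iii are locally uniform in the open half-planes.
\end{lem}

\begin{proof}
First let $\eta$ be real. If $(V_1,V_2)$ solves \eqref{ZS}, then $g=(V_1-V_2)/\sqrt{\eta+A}$ satisfies
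\[
g''=\big(\eps^{-2}(\eta^2-A^2)+g_0\big)g
\]
off $\Sigma$, with $g_0$ smooth and independent of $\eps$. There are finitely many turning points, all simple and outside $\Sigma$. We use the classical theory of such equations \cite[Chapters 10 and 11]{Olv74}. Away from the turning points there are two solutions with complete WKB expansions. Near each turning point there are two solutions with complete expansions in terms of $\Ai$, $\operatorname{Bi}$ and their derivatives. The expansions are uniform in $\eta$, and their coefficients are smooth in $\eta$.

Take $\nu$ as a limit from $Q_+$, and follow the right Jost solution from $+\infty$ to $0$. The turning points and $\Sigma$ cut $\R_+$ into intervals. On the unbounded one the solution is the decaying WKB solution, up to a factor $1+O(\eps)$ which is holomorphic near $i\eta_0$ by Lemma \ref{lem:wkb}. We absorb this factor in $c_+$. On an interval with right endpoint $b$, write the solution as
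\[
e^{i\Phi(y)/\eps}\Big(a_1e^{2i\int_y^b\nu/\eps}\,w_1(y)+a_2\,w_2(y)\Big).
\]
Crossing an interval $I$ multiplies $a_1$ by $\exp(2i\int_I\nu/\eps)$. This factor is a harmonic if $A>\eta$ on $I$, and is exponentially small otherwise. Crossing an endpoint multiplies $(a_1,a_2)$ by a matrix of symbols whose $(2,2)$ entry is elliptic. At a point of $\Sigma$ this is Lemma \ref{lem:refl}. At a turning point it is the Airy connection formula, and only the second row or the second column matters there.

After the last interval on which $A<\eta$, the solution is therefore a scalar multiple of a vector involving only the $\zeta_j$. Thus $n_+=c_+N_++O(\eps^\infty)$ on the axis near $i\eta_0$, where $N_+|_{\zeta=0}$ is an elliptic multiple of $w_2^+$. Apart from the absorbed factor, $c_+$ is a polynomial in the more distant harmonics, with an elliptic constant term.

In particular $n_+=O(1)$ on a fixed segment of the axis, while $|n_+|\le e^{\Lambda_+/\eps}$ in $Q_+$. The two-constants theorem gives $n_+=O(e^{C\re z/\eps})$ near $i\eta_0$. Applying it again, now in the variable $w$, extends $n_+=c_+N_++O(\eps^\infty)$ to $\re w>0$. There all the harmonics tend to zero. So $c_+\asymp1$, and $n_+$ equals $w_2^++o(1)$ up to a factor $\asymp1$.

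The same argument applies to $n_-$ in $Q_-$. There $N_-|_{\zeta=0}$ is an elliptic multiple of $w_1^-$, for the branch of $\nu$ taken from $Q_-$. Lemma \ref{lem:refl} gives statement i. Because $A$ is real, $n_\pm(-z^*)=n_\pm(z)^*$, which describes each vector in the other quadrant. So in either quadrant $n_-$ and $n_+$ approach the directions $w_1^-$ and $w_2^+$ for that quadrant's branch. These are transversal by Lemma \ref{lem:refl}.
\end{proof}

\subsection{A frame built from Pad\'e approximation}
As $t$ grows, arbitrarily many products of harmonics compete with $\mathcal E^2$. We treat them together by making their rates nearly commensurable.

\begin{lem}\label{lem:pade}
Let $M$ be a positive integer, and suppose that no relation \eqref{res} with $\sum m_j\le6dM^d$ holds at $\eta_0$. Then there is a matrix $B(w)$, entire and bounded by a power of $1/\eps$ on compact sets, with the following properties.
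\begin{enumerate}[i.]
\item Each column $b$ of $B$ satisfies, locally uniformly in $\re w\neq0$,
\[
|\mathcal E|^{-1}|\det(b,n_+)|+|\mathcal E|\,|\det(b,n_-)|=O\big(\eps^{-16dt\eta_\eps|\re w|/M}\big).
\]
\item $\sup_{|w|\le1}|\det B|\ge\eps^{C}$ for some $C$ and all small $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
By Dirichlet's theorem there are integers $1\le n\le M^d$ and $n_j\ge0$ with $|n\tau_j/2t-n_j|<1/M$ at $\eta_0$, and hence at $\eta_\eps$. Put $\chi=e^{2itz^2/n\eps}$, so that $\chi^n=\mathcal E^2$, and write $\zeta_j=\chi^{\pm n_j}\varrho_j$. By \eqref{sizes},
\begin{equation}\label{slow}
\varrho_j=O\big(\eps^{-4t\eta_\eps|\re w|/nM}\big).
\end{equation}
Treat $\chi$ and the $\varrho_j$ as independent variables. Then $N_\pm$ is a polynomial in $\chi^{\pm1}$, with coefficients of degree at most $d$ in $\varrho$.

For a vector polynomial $\tilde b(\chi)$ of degree at most $n$, let $\mathcal M\tilde b$ list the coefficients of $\chi^0,\dots,\chi^n$ in $\det(\tilde b,N_+)$ and in $\det(\tilde b,N_-)$. This defines a square matrix $\mathcal M$ of size $2n+2$. Let $\tilde b_1$ be the column of its adjugate belonging to the coefficient of $\chi^n$ in the first list. Let $\tilde b_2$ be the column belonging to the coefficient of $\chi^0$ in the second. For both vectors, $\det(\tilde b,N_+)$ contains only powers $\chi^i$ with $i\ge n$, and $\det(\tilde b,N_-)$ only powers with $i\le0$. Define
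\[
B=\mathcal E^{-1}(\tilde b_1,\tilde b_2).
\]

The coefficients of $\tilde b$ and of $\det(\tilde b,N_\pm)$ have degree at most $(2n+2)d\le4nd$ in $\varrho$. By \eqref{slow} they are $O(K)$, where $K=\eps^{-16dt\eta_\eps|\re w|/M}$. For $\re w>0$ we have $|\chi|<1$, so $\det(\tilde b,N_+)=O(K\chi^n)$ and $\tilde b=O(K)$. For $\re w<0$ we have $|\chi|>1$, so $\tilde b=O(K\chi^n)$ and $\det(\tilde b,N_-)=O(K)$. With Lemma \ref{lem:harm} this proves statement i.

Give $\chi$ weight $1$ and $\varrho_j$ weight $\mp n_j$, so that $N_\pm$ have weight zero. The entry of $\mathcal M$ leading from the coefficient of $\chi^i$ to that of $\chi^{i'}$ has weight $i-i'$. Hence $\tilde b_1$ has weight $n$, $\tilde b_2$ has weight $0$, and $\det B$ has weight $0$. A monomial $\chi^i\varrho^m$ of weight zero equals $\zeta^m$. At $\varrho=0$ the matrix $\mathcal M$ is block diagonal, with $n+1$ blocks of determinant $\pm\Delta$. So $\tilde b_1=\pm\Delta^n\chi^nN_-$ and $\tilde b_2=\pm\Delta^nN_+$ there. Consequently
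\[
\det B=\pm\Delta^{2n+1}+\sum_{0<|m|\le6nd}c_m\,e^{2i\Theta_m/\eps},\qquad\Theta_m=\sum m_j\Theta_j,
\]
with symbols $c_m$ and $m_j\ge0$. By hypothesis $\Theta_m'(\eta_0)\ne0$.

The operator $1-(\eps/2i\Theta_m')\partial_\eta$ preserves the form of each term. It gains a factor $\eps$ in the $m$th term, and multiplies the first term by $1+O(\eps)$. Apply each of these operators $k(2n+1)+1$ times, and evaluate at $w=0$. The result is $\pm\Delta^{2n+1}(1+O(\eps))$. Since $\eps\partial_\eta=il^{-1}\partial_w$, Cauchy's estimates bound it by $C\sup_{|w|\le1}|\det B|$. This proves statement ii.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper} and Theorem \ref{thm:wall}}
Suppose that $\sup D_\eps\ge3\mu>0$ along a sequence $\eps\to0$. Put $\Lambda=\Lambda_++\Lambda_-$ and $\omega=\omega_++\omega_-$. Note that $D_\eps\le\Lambda$.

\emph{Step 1: the constants.} Choose a closed disk in each of $Q_\pm$ on which $\Lambda\le\mu$. By Hopf's lemma there is $c>0$ such that the harmonic measures of these disks in $Q_\pm$ are at least $c|\re z|/\mu$ near the compact set $i\R\cap\{\Lambda\ge2\mu\}$. Put $d_0=|\Sigma|+1$, and choose $M$ with $16d_0t\sup A\le cM/2$.

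Let $\mathcal N\subset[0,\sup A]$ consist of $0$, the levels that are not regular, and the levels with a relation \eqref{res} for which $\sum m_j\le6d_0M^{d_0}$. It is compact and has measure zero. Let $0\le\varphi\le1$ be smooth and equal to $1$ near $\mathcal N$, and set
\[
U(z)=\int_0^\infty\log\left|\frac{z+i\eta}{z-i\eta}\right|\varphi\,\omega\dd\eta .
\]
Both $U$ and $\Lambda-U$ are lower semicontinuous, so $U$ is continuous. By Dini's theorem $U\to0$ uniformly as $\varphi$ decreases to the indicator of $\mathcal N$. Fix $\varphi$ so that $0\le U\le\mu$.

\emph{Step 2: the maximum.} The function $D_\eps-U$ is subharmonic off $iK_0$, where $K_0=[0,\sup A]\cap\operatorname{supp}(1-\varphi)$. It therefore attains its maximum, which is at least $2\mu$, at a point $z_\eps=i\eta_\eps$ with $\eta_\eps\in K_0$. Pass to a subsequence with $\eta_\eps\to\eta_0\notin\mathcal N$.

On the two disks, $D_\eps-U$ is at least $\mu$ below its maximum. By Step 1 it is at least $c|\re z|$ below its maximum near $z_\eps$. The density $\varphi\omega$ is smooth near $\eta_0$. So $U$ is smooth up to the axis from either side, with normal derivative $-\pi\varphi\omega\le0$. Hence, for some real $\gamma_\eps$,
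\begin{equation}\label{peak}
D_\eps(z)\le D_\eps(z_\eps)+\gamma_\eps\im(z-z_\eps)-c|\re z|+C|z-z_\eps|^2 .
\end{equation}
Put $\hat T=T\exp\big((-D_\eps(z_\eps)+i\gamma_\eps(z-z_\eps))/\eps\big)$, an entire function of $w$. By \eqref{TG} and \eqref{n},
\[
e^{D_\eps/\eps}=\max\big(|\mathcal E\,Tn_-|,\,|\mathcal E^{-1}Tn_+|\big).
\]
So \eqref{peak} becomes
\begin{equation}\label{That}
\max\big(|\mathcal E\,\hat Tn_-|,\,|\mathcal E^{-1}\hat Tn_+|\big)\le2\eps^{c|\re w|}.
\end{equation}
The left side equals $1$ at $w=0$. By Lemma \ref{lem:harm}.iv, $\|\hat T(0)\|$ is bounded below.

\emph{Step 3: compactness.} We use the following fact \cite[Theorem 4.1.9]{Hor83}. A sequence of subharmonic functions on a domain, locally bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{loc}$ to a subharmonic function.

For every vector $b$,
\begin{equation}\label{expand}
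\hat Tb=\frac{\det(b,n_+)\,\hat Tn_--\det(b,n_-)\,\hat Tn_+}{\det(n_-,n_+)} .
\end{equation}
Thus $l^{-1}\log\|\hat T\|\le C-l^{-1}\log|\det(n_-,n_+)|$ on compact sets. Now $\log|\det(n_-,n_+)|=\log|a|+\Lambda/\eps$, and $\Lambda$ is affine up to $O(\eps l)$. So $l^{-1}\log|\det(n_-,n_+)|$ differs by $O(1)$ from a subharmonic function of $w$. By Lemma \ref{lem:harm} it is locally bounded above and bounded at $w=1$. It is therefore bounded in $L^1_{loc}$. By the sub-mean inequality, $l^{-1}\log\|\hat T\|$ is locally bounded above.

Let $B$ be the matrix of Lemma \ref{lem:pade}. Neither $l^{-1}\log\|\hat T\|$ nor $l^{-1}\log|\det B|$ tends to $-\infty$ locally uniformly along any subsequence. So we may assume that both converge in $L^1_{loc}$. Since $\|\hat T\|\,|\det B|\le\|\hat TB\|\,\|B\|$, a subsequence of $l^{-1}\log\|\hat TB\|$ converges to a subharmonic function $H\not\equiv-\infty$ on $\C$.

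\emph{Step 4: the contradiction.} Insert the columns of $B$ in \eqref{expand}. By \eqref{That}, Lemma \ref{lem:harm}.iii, Lemma \ref{lem:pade}.i and the choice of $M$,
\[
\hat TB=O\big(\eps^{c|\re w|/2}\big)
\]
locally uniformly in $\re w\ne0$. Hence $H\le-c|\re w|/2$ almost everywhere, and so everywhere. A subharmonic function on $\C$ which is bounded above is constant, and no finite constant satisfies this bound. This proves Proposition \ref{prop:upper}, and with it Theorem \ref{thm:wall}. \qed

\begin{thebibliography}{DKMVZ99}

\bibitem[BiM19]{BiM19} D.~Bilman and P.~D.~Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem[BM17]{BM17} G.~Biondini and D.~Mantzavinos, Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability, \emph{Comm. Pure Appl. Math.} 70 (2017).

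\bibitem[BKS11]{BKS11} A.~Boutet de Monvel, V.~Kotlyarov and D.~Shepelsky, Focusing NLS equation: long-time dynamics of step-like initial data, \emph{Int. Math. Res. Not.} (2011).

\bibitem[BK99]{BK99} J.~C.~Bronski and J.~N.~Kutz, Numerical simulation of the semi-classical limit of the focusing nonlinear Schr\"odinger equation, \emph{Phys. Lett. A} 254 (1999).

\bibitem[CM02]{CM02} S.~R.~Clarke and P.~D.~Miller, On the semi-classical limit for the focusing nonlinear Schr\"odinger equation: sensitivity to analytic properties of the initial data, \emph{Proc. R. Soc. Lond. A} 458 (2002).

\bibitem[DKMVZ99]{DKMVZ99} P.~Deift, T.~Kriecherbauer, K.~T-R McLaughlin, S.~Venakides and X.~Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem[EGKK93]{EGKK93} G.~A.~El, A.~V.~Gurevich, V.~V.~Khodorovskii and A.~L.~Krylov, Modulational instability and formation of a nonlinear oscillatory structure in a focusing medium, \emph{Phys. Lett. A} 177 (1993).

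\bibitem[EKT16]{EKT16} G.~A.~El, E.~G.~Khamis and A.~Tovbis, Dam break problem for the focusing nonlinear Schr\"odinger equation and the generation of rogue waves, \emph{Nonlinearity} 29 (2016).

\bibitem[FFM80]{FFM80} H.~Flaschka, M.~G.~Forest and D.~W.~McLaughlin, Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem[FK20]{FK20} S.~Fujii\'e and S.~Kamvissis, Semiclassical WKB problem for the non-self-adjoint Dirac operator with analytic potential, \emph{J. Math. Phys.} 61 (2020).

\bibitem[G\'er93]{Ger93} P.~G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, \emph{S\'eminaire \'Equations aux D\'eriv\'ees Partielles}, \'Ecole Polytechnique, 1992--1993.

\bibitem[HK21]{HK21} N.~Hatzizisis and S.~Kamvissis, Semiclassical WKB problem for the non-self-adjoint Dirac operator with a multi-humped decaying potential, arXiv:2106.07253.

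\bibitem[H\"or83]{Hor83} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[JM14]{JM14} R.~Jenkins and K.~D.~T-R McLaughlin, Semiclassical limit of focusing NLS for a family of square barrier initial data, \emph{Comm. Pure Appl. Math.} 67 (2014); arXiv:1106.1699.

\bibitem[Kam97]{Kam97} A.~M.~Kamchatnov, New approach to periodic solutions of integrable equations and nonlinear theory of modulational instability, \emph{Phys. Rep.} 286 (1997).

\bibitem[KMM03]{KMM03} S.~Kamvissis, K.~D.~T-R McLaughlin and P.~D.~Miller, \emph{Semiclassical Soliton Ensembles for the Focusing Nonlinear Schr\"odinger Equation}, Ann. of Math. Studies 154, Princeton, 2003.

\bibitem[Olv74]{Olv74} F.~W.~J.~Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem[Ran95]{Ran95} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge, 1995.

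\bibitem[TT95]{TT95} K.~Takasaki and T.~Takebe, Integrable hierarchies and dispersionless limit, \emph{Rev. Math. Phys.} 7 (1995).

\bibitem[Tho08]{Tho08} L.~Thomann, Instabilities for supercritical Schr\"odinger equations in analytic manifolds, \emph{J. Differential Equations} 245 (2008).

\bibitem[TVZ04]{TVZ04} A.~Tovbis, S.~Venakides and X.~Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem[Tsu87]{Tsu87} Y.~Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, \emph{Funkcial. Ekvac.} 30 (1987).

\bibitem[ZS72]{ZS72} V.~E.~Zakharov and A.~B.~Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, \emph{Soviet Phys. JETP} 34 (1972).

\end{thebibliography}

\end{document}
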